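\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmi}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Sharp rarefaction of real algebraic varieties of type I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a random real plane curve of degree $d$ divides its complexification with probability $\exp(-\Theta(d^3))$. More generally, in a real projective manifold of dimension $n$, a random complete intersection of degree $d$ and of any positive dimension is of type~I with probability at most $\exp(-cd^{n+1})$. The exponent $n+1$ is optimal as soon as the manifold has a real point. The proof shows that, outside an event of this size, the imaginary points where the equations are nearly singular lie close to one hypersurface of low degree, and that away from this hypersurface the Lefschetz theorem holds locally. With the same probability, the components of the real locus are independent in the mod $2$ homology of the complex locus.
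\end{abstract}

\maketitle

\section{Introduction}

Real algebraic varieties of large degree come in too many shapes to be listed, and \emph{Random Algebraic Geometry} asks instead how likely each shape is. For the Betti numbers of the real locus much is known. In an ambient space of dimension $n$, their mean for equations of degree $d$ is of order $d^{n/2}$ \cite{GW2}. Gayet and Welschinger \cite{GW1} showed that maximal curves on a surface have probability $O(e^{-cd})$. Diatta and Lerario \cite{DL} obtained a bound of this order for Kostlan hypersurfaces with large Betti numbers or deep nests. Ancona \cite{An1,An2} treated maximal complete intersections in any real projective manifold, with the bound $O(e^{-c\sqrt d\log d})$ in general and $O(e^{-cd})$ for analytic metrics. For recent results on nests see \cite{KB}.

These works concern the real locus by itself. Since Klein \cite{Klein}, real curves have also been sorted by the position of the real locus inside the complex one. A curve is \emph{dividing}, or of \emph{type I}, if its real points disconnect its Riemann surface. The genus, the number of real components and the type determine a real curve up to equivariant homeomorphism. Dividing curves are those which carry Rokhlin's complex orientations \cite{Rokhlin}, and those which admit a totally real pencil \cite{Ahlfors}. Viro extended the notion to higher dimensions, see \cite{Viro,DK}.

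How likely is type I? To our knowledge the order of this probability was unknown even for plane curves. It cannot be read off from Betti numbers: a dividing plane curve may have only $\lceil d/2\rceil$ components, which is the order of the mean, and already in degree five there are isotopic curves of different types \cite{Rokhlin}. In this paper we answer the question in all dimensions.

We work in the model of \cite{GW1,An2}. Let $X$ be a connected complex projective manifold of dimension $n\geq 2$, with an antiholomorphic involution $x\mapsto\bar x$ whose fixed set is $\R X$. Let $L$ be a real holomorphic line bundle on $X$ with a smooth invariant metric of positive curvature $\omega$. Fix $1\le r\le n-1$ and set $p=n-r$. We take independent real sections $s_1,\ldots,s_r$ of $L^d$, standard gaussian for the $L^2$ product, and write
\[
s=(s_1,\ldots,s_r),\qquad Z=\{s=0\}\subset X,\qquad \R Z=Z\cap\R X .
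\]
For large $d$ the variety $Z$ is almost surely smooth of complex dimension $p$. When $X=\CP^n$ and $L=\mathcal O(1)$ has the Fubini--Study metric, the $s_i$ are \emph{Kostlan} polynomials.

We say that $Z$ is of \emph{type I} if $\R Z\neq\emptyset$ and the class in $H^p(Z;\Z_2)$ dual to $\R Z$ is the restriction of a class of $X$. We say that it is of \emph{absolute} type I if moreover this class is zero. A curve is dividing exactly when it is of absolute type I. For $X=\CP^n$, type I is the union of Viro's absolute and relative types.

\begin{thmi}[Rarefaction of type I]
There exists $c>0$ such that, for all large $d$,
\[
\PP\{Z\text{ is of type I}\}\le e^{-cd^{n+1}} .
\]
If $\R X\ne\emptyset$, there exist $C>0$ and an integer $d_0$ such that, for all large multiples $d$ of $d_0$,
\[
\PP\{Z\text{ is of absolute type I}\}\ge e^{-Cd^{n+1}} .
\]
For Kostlan polynomials, $\PP\{Z\text{ is of type I}\}\ge e^{-Cd^{n+1}}$ for all large $d$.
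\end{thmi}

Let us describe the proof of the upper bound. To show that a curve does not divide, one joins a point to its conjugate without meeting the real locus. In general we look for a map $S^p\to Z\setminus\R Z$ which takes antipodal points to conjugate points. We first find such a sphere in $X$, far from $\R X$, and then push it into $Z$.

The last part of this motion needs a lower bound on a quantity $\delta(s,x)$, which measures how far $s$ is from being singular at $x$. Controlling topology through this quantity is the technique of \cite{DL,An1,An2}, where it is bounded below at all real points at once. We cannot ask for a uniform bound, because $\delta(s,x)\le e^{-\eta d}$ holds at a given point with probability at least $e^{-Cd}$. So we allow ill-conditioned points, as Nazarov and Sodin \cite{NS} allow unstable discs, and we locate them algebraically. With probability at least $1-e^{-cd^{n+1}}$ there is a section $g$ of degree at most $\eps d$ and of supremum one such that, away from $\R X$,
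\[
\{\delta(s,\cdot)\le e^{-\eta d}\}\subset\{|g|\le e^{-\eta d}\}.
\]

This is Proposition \ref{prop:g}, and it is the only probabilistic step. Three deterministic steps follow. We adapt the Morse theoretic proof of the Lefschetz theorem \cite{AF,Bott} so that the deformation avoids the set where $g$ is small (Proposition \ref{prop:morse}). We use this once to produce the sphere (Proposition \ref{prop:sphere}). We use it again, together with Newton's flow, to move the sphere into $Z$ (Theorem \ref{thm:lef}).

\subsection{Consequences}
A Kostlan plane curve of degree $d$ is dividing with probability $\exp(-\Theta(d^3))$, and a Kostlan surface in $\CP^3$ is of type I with probability $\exp(-\Theta(d^4))$. The exponent depends only on the ambient dimension: for instance, the intersection of two Kostlan surfaces is a dividing curve with probability $\exp(-\Theta(d^4))$.

The upper bound holds in a stronger form (Theorem \ref{thm:upper} below). Outside an event of probability $e^{-cd^{n+1}}$, the components of $\R Z$ have a dual system of spheres in $Z$ which are contractible in $X$. In particular they are linearly independent in $H_p(Z;\Z_2)$.

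\begin{remark}
If $Z$ is maximal, then $\R Z$ is dual to the middle Wu class of $Z$ \cite{DK}, which comes from $X$ by adjunction. Maximal varieties are therefore of type I, and Theorem~A also strengthens the bounds for them quoted above. We do not claim that the exponent is optimal for this smaller class. Nor do we determine the best constants in Theorem~A.
\end{remark}

\section{Spaces of sections and interpolation}

We write $H_j=H^0(X,L^j)$. The real structure gives an antilinear involution $\tau\mapsto\bar\tau$ of $H_j$, with $|\bar\tau(x)|=|\tau(\bar x)|$, and we denote its fixed space by $\R H_j$. The $L^2$ norm is $\|\tau\|$ and the supremum norm is $\|\tau\|_\infty$. The \emph{jet} of $\tau$ at $x$ is $(\tau(x),\nabla\tau(x))$, where $\nabla$ is the Chern connection; it lies in a Hermitian space of dimension $n+1$. We normalize $dd^c$ so that $dd^c\log|\tau|=-j\omega$ off the zeros of $\tau\in H_j$. The words \emph{invariant} and \emph{equivariant} refer to conjugation. The degree $d$ is always large, and $C$ denotes constants independent of $d$.

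We use four standard facts.
\begin{enumerate}
\item[(F1)] The dimension of $H_j$ is of order $j^n$. For $j\ge1$ and $\tau\in H_j$, Cauchy estimates on balls of radius $j^{-1/2}$ give
\[
\sup_X\big(|\tau|+|\nabla\tau|+|\nabla^2\tau|\big)\le Cj^n\|\tau\|.
\]
\item[(F2)] (Peak sections \cite{Tian}.) Fix $\rho>0$ and let $j$ be large. If $\mathrm{dist}(x,y)\ge\rho$, then every jet at $x$ of norm at most one is the jet of some $\tau\in H_j$ which has zero jet at $y$ and satisfies $\|\tau\|_\infty\le j$.
\item[(F3)] There is $C_0=C_0(X,L)$ such that, if $j\ge1$, $\tau\in H_j$, $\|\tau\|_\infty=1$ and $F$ is a component of $\R X$, then
\[
\frac1{\mathrm{vol}\,X}\int_X\log|\tau|\ge -C_0j
\qquad\text{and}\qquad \sup_F|\tau|\ge e^{-C_0j}.
\]
Indeed, $\omega$-plurisubharmonic functions with supremum zero form a compact subset of $L^1$, and their suprema on a non-pluripolar set are bounded below \cite{GZ}. By the first inequality, a product of sections of supremum one and of total degree $k$ has supremum at least $e^{-C_0k}$.
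\item[(F4)] (Lefschetz \cite{Bott}.) If $s$ vanishes transversally, then the pair $(X,Z)$ is $p$-connected.
\end{enumerate}

Let $M=\dim H_m$ and $\Lambda\geq1$. We say that $(x_1,\ldots,x_M)\in X^M$ is \emph{$\Lambda$-poised} if there are $\ell_1,\ldots,\ell_M\in H_m$ such that
\[
|\ell_i(x_i)|=1,\qquad \ell_i(x_j)=0\ \text{ for } j\ne i,\qquad \|\ell_i\|_\infty\le\Lambda .
\]
At such points, the jets of \emph{real} sections of higher degree can be prescribed at a controlled cost.

\begin{prop}\label{prop:jets}
Let $K\subset X$ be a compact set disjoint from its conjugate, let $0<\alpha<1/8$ and let $m=\lfloor\alpha d\rfloor$. For every $\Lambda$-poised tuple in $K$, the real linear map which sends $\tau\in\R H_d$ to its jets at $x_1,\ldots,x_M$ is onto, and its smallest singular value is at least $d^{-C}\Lambda^{-8}$.
\end{prop}

\begin{proof}
Fix $i$. The conjugate sections $\bar\ell_1,\ldots,\bar\ell_M$ form a basis of $H_m$, and the $j$-th coefficient of a section in this basis has modulus equal to its norm at $\bar x_j$. By (F2), some section in $H_m$ has norm one at $x_i$ and supremum at most $d$. Expanding it, we find $j$ such that $|\bar\ell_j(x_i)|\ge (dM)^{-1}$.

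Set $q=(\ell_i\bar\ell_j)^2\in H_{4m}$. It has zero jet at $x_l$ for $l\ne i$ and at $\bar x_l$ for $l\ne j$. Moreover, by (F1),
\[
|q(x_i)|\ge d^{-C},\qquad \sup_X(|q|+|\nabla q|)\le d^C\Lambda^4 .
\]
To give $q\tau$ a prescribed jet of norm at most one at $x_i$, we must give $\tau\in H_{d-4m}$ a certain jet of norm at most $d^C\Lambda^4$ there. By (F2) we can do so with a section $\tau$ which has zero jet at $\bar x_j$ and satisfies $\|\tau\|_\infty\le d^C\Lambda^4$. Then $q\tau$ has zero jet at all the points $\bar x_l$.

Hence the real section $q\tau+\overline{q\tau}$ has the prescribed jet at $x_i$, zero jet at the other $x_l$, and norm at most $d^C\Lambda^8$. Summing over $i$ costs a factor $M\le Cd^n$.
\end{proof}

\section{Gaussian measures and ill-conditioned points}

Let $\sigma(s,x)$ be the $r$-th singular value of the complex linear map $\nabla s(x):T_xX\to(L^d_x)^r$, and set
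\[
\delta(s,x)=\max\{|s(x)|,\ \sigma(s,x)\}.
\]
This is a pointwise form of the distance to the discriminant, compare \cite{Raffalli} and \cite[Section 4]{DL}.

We say that $s$ is \emph{moderate} if $\|s\|\le d^{n+1}$. Since $s$ is a standard gaussian vector in dimension $O(d^n)$, it is moderate with probability at least $1-e^{-d^{n+1}}$. For moderate $s$, (F1) gives
\begin{equation}\label{eq:mod}
|s|+|\nabla s|+|\nabla^2s|\le d^{3n}.
\end{equation}
In particular $\sigma(s,\cdot)$ and $\delta(s,\cdot)$ are then $d^{3n}$-Lipschitz.

\begin{prop}\label{prop:g}
Let $K\subset X\setminus\R X$ be compact and let $\eta,\eps>0$. There exists $c>0$ such that the following holds with probability at least $1-e^{-cd^{n+1}}$. The system $s$ is moderate, and there are $1\le k\le\eps d$ and $g\in\R H_k$ with $\|g\|_\infty=1$ such that, for $x\in K$,
\[
\delta(s,x)\le e^{-\eta d}\implies |g(x)|\le e^{-\eta d}.
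\]
\end{prop}

\begin{proof}
Set $t=e^{-\eta d}$, $t'=2d^{3n}t$ and $\kappa=1/(32r(n+1))$. Let $m=\lfloor\alpha d\rfloor$ and $M=\dim H_m$, where $\alpha\in(0,1/8)$ is fixed at the end. Assume first that $K$ is disjoint from its conjugate. Choose a $t$-net $\mathcal N\subset K$ with at most $Ct^{-2n}$ points, and consider the random set
\[
S=\{x\in\mathcal N:\ \delta(s,x)\le t'\}.
\]

We start by showing that $S$ is unlikely to contain a $t^{-\kappa}$-poised tuple. Fix such a tuple in $\mathcal N$. The jets of $s$ at its points form a gaussian vector of real dimension $2r(n+1)M$. By Proposition \ref{prop:jets}, its density is at most
\[
\big(d^Ct^{-8\kappa}\big)^{2r(n+1)M}\le\big(d^{C'}t^{-1/2}\big)^M .
\]
Suppose that $s$ is moderate and $\delta(s,x)\le t'$. Then $|s(x)|\le t'$, and the $r\times n$ matrix $\nabla s(x)$ has entries bounded by $d^{3n}$. One of its rows lies within $\sqrt r\,t'$ of the span of the others, which has complex codimension at least $n-r+1$. By Fubini's theorem, the jet of $s$ at $x$ lies in a fixed set of volume at most
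\[
d^C\,t^{2r}\,t^{2(n-r+1)}=d^Ct^{2n+2}.
\]
There are at most $(Ct^{-2n})^M$ tuples in $\mathcal N$. So the probability that $s$ is moderate and $S$ contains a $t^{-\kappa}$-poised tuple is at most
\[
\big(d^Ct^{3/2}\big)^M\le t^M=e^{-\eta dM},
\]
and $M$ is at least a constant times $d^n$.

Suppose now that $s$ is moderate and that $S$ contains no such tuple. We claim that some $f\in H_m$ with $\|f\|_\infty=1$ satisfies $|f|\le t^\kappa$ on $S$. Otherwise $S\neq\emptyset$ and
\begin{equation}\label{eq:norming}
\|f\|_\infty\le t^{-\kappa}\max_S|f|\qquad\text{for all }f\in H_m .
\end{equation}
In particular restriction to $S$ is injective on $H_m$. Take a basis $f_1,\ldots,f_M$ of $H_m$ and \emph{Fekete points} of $S$, that is, points $x_1,\ldots,x_M\in S$ which maximize $|\det(f_i(x_j))|$. The maximum is positive, and by Cramer's rule the corresponding Lagrange sections satisfy $|\ell_i|\le1$ on $S$. By \eqref{eq:norming} the tuple is $t^{-\kappa}$-poised, a contradiction.

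If $x\in K$ and $\delta(s,x)\le t$, then the point of $\mathcal N$ nearest to $x$ belongs to $S$. By (F1) it follows that
\[
|f(x)|\le t^\kappa+d^Ct\le 2t^\kappa .
\]

Finally, a general $K$ is a union of $\nu$ compact sets, each disjoint from its conjugate. Apply the above to each of them, call $g_1,\ldots,g_\nu$ the resulting sections, and set
\[
G=(g_1\bar g_1\cdots g_\nu\bar g_\nu)^{2/\kappa}\in\R H_k,\qquad k=4\nu m/\kappa .
\]
We have $|G(x)|\le 2^{2/\kappa}t^2$ whenever $x\in K$ and $\delta(s,x)\le t$, while $\|G\|_\infty\ge e^{-C_0k}$ by (F3). We fix $\alpha$ so small that $k\le\eps d$ and $C_0k\le\eta d/2$. Then $g=G/\|G\|_\infty$ has the required properties.
\end{proof}

\section{Deformations}

Everything in this section is deterministic. We begin by moving well-conditioned approximate zeros to true ones.

\begin{prop}\label{prop:newton}
Let $\eta>0$, let $s$ be moderate and let
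\[
N=\{x\in X:\ |s(x)|\le e^{-3\eta d},\ \delta(s,x)\ge e^{-\eta d}\}.
\]
For large $d$, the inclusion of $N$ in $X$ is equivariantly homotopic to a map into $Z$. The homotopy fixes $N\cap Z$ and moves points by at most $2e^{-2\eta d}$.
\end{prop}

\begin{proof}
Where $\nabla s$ is onto, let $\xi$ be the shortest tangent vector such that $\nabla_\xi s=-s$. This vector field is smooth and invariant, $|\xi|\le|s|/\sigma$, and along its flow $|s|$ decays like $e^{-t}$. On $N$ we have $\sigma\ge e^{-\eta d}$. As long as $\sigma\ge e^{-\eta d}/2$, a trajectory starting in $N$ has speed at most $2e^{-2\eta d}e^{-t}$, hence length at most $2e^{-2\eta d}$. Over this length $\sigma$ changes by at most $2d^{3n}e^{-2\eta d}<e^{-\eta d}/2$. So the bound on the speed holds for all $t\ge0$, and the flow converges uniformly on $N$ to a map into $Z$.
\end{proof}

From now on $P$ denotes a compact smooth manifold of dimension at most $p$, possibly with boundary, with a smooth \emph{free} involution. The main example is $S^p$ with the antipodal map. Equivariant maps $P\to X$ are the sections of the bundle $(P\times X)/\Z_2\to P/\Z_2$, so the usual transversality theorem applies to them and to invariant submanifolds of $X$.

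In the next statement $u$ is the function we want to decrease, and $v$ keeps the deformation in a prescribed region.

\begin{prop}\label{prop:morse}
Let $u:X\to[-\infty,\infty)$ and $v:X\to(-\infty,\infty]$ be continuous invariant functions, smooth where they are finite. Assume that, at each point where both are finite, $dd^cu$ and $dd^c(u+v)$ are negative definite on a common complex subspace of dimension $p+1$. Let $\phi:P\to\{v<0\}$ be a continuous equivariant map with $(u+v)\circ\phi<0$. Then $\phi$ is equivariantly homotopic, inside $\{v<0\}$, to a map into $\{u<0\}$. The homotopy is stationary where $u\circ\phi=-\infty$.
\end{prop}

\begin{proof}
By Sard's theorem there are arbitrarily small $a,b>0$ such that $(-a,-b)$ is a regular value of $(u,v)$. Set $w=-v-b$, which is bounded above, and consider on $\{w>0\}$ the function
\[
h=\frac{u+a}{w}.
\]
If $a,b$ are small, then $w\circ\phi>0$ and $h\circ\phi<1$. Choose regular values $0<t_0<t_1<1$ of $h$ such that $h\circ\phi<t_1$ and $t_0\max w<a$. Then $u<0$ on $\{h\le t_0\}$, so it suffices to push $\phi$ into this set.

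Let $B=\{w>0,\ t_0\le h\le t_1\}$. On $B$ we have $0<u+a<w$. For $\theta>0$ the set $B_\theta=B\cap\{w\ge\theta\}$ is compact. As $\theta\to0$, its side $B\cap\{w=\theta\}$ enters every neighborhood of $\{u=-a,\ v=-b\}$, where $du$ and $dv$ are independent. We can therefore fix $0<\theta<\min w\circ\phi$ such that $dh$ and $dw$ are independent along the side. By a partition of unity and averaging, we choose an invariant metric on $T^*X$ for which $dh$ and $dw$ are orthogonal near the side.

The critical points of $h$ in $B_\theta$ form a compact subset of $\{t_0<h<t_1,\ w>\theta\}$. Let $x$ be one of them and let $t=h(x)$. From $u+a-tw=w(h-t)$ we see that $x$ is a critical point of
\[
u+tv=(1-t)u+t(u+v),
\]
and that the Hessian $Q$ of this function at $x$ is a positive multiple of the Hessian of $h$. By assumption, $Q(\xi)+Q(i\xi)<0$ for all nonzero $\xi$ in a complex subspace $E$ of dimension $p+1$. A real subspace $E'\subset E$ on which $Q\ge0$ must then satisfy $E'\cap iE'=0$, so its real dimension is at most $p+1$. Hence $Q$ has at least $p+1$ negative eigenvalues.

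Invariant Morse functions are dense among invariant smooth functions \cite{Wasserman}. We make a $C^2$-small invariant change of $h$, supported near the above critical set, so that its critical points in $B_\theta$ become nondegenerate. They all have index at least $p+1$.

Now follow the flow of $-\nabla h$. It preserves $w$ near the side of $B_\theta$. Thus a trajectory starting in $B\cap\{w>\theta\}$ stays in $B_\theta$ until it reaches the level $t_0$, and if it never reaches this level it converges to a critical point. The stable manifolds of the critical points have codimension at least $p+1>\dim P$. After a small equivariant perturbation supported in $\{h\circ\phi>0\}$, the image of $\phi$ misses all of them. We then let each point of the image with $h>t_0$ flow down to the level $t_0$, and leave the other points fixed. The arrival time is continuous because $t_0$ is a regular value.
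\end{proof}

As a first application we find equivariant spheres which stay away from the real locus and from a given hypersurface. The set $K$ and the constant $R$ below do not depend on the hypersurface or on its degree.

\begin{prop}\label{prop:sphere}
Assume $\R X\neq\emptyset$. There exist an invariant compact set $K\subset X\setminus\R X$ and $R>0$ with the following property. For every $k\ge1$, every $g\in\R H_k$ with $\|g\|_\infty=1$ and every $x\in\R X$, the constant map $S^p\to\{x\}$ is equivariantly homotopic in $X$ to a map into $K\cap\{|g|\ge e^{-Rk}\}$.
\end{prop}

\begin{proof}
As in \cite{An1}, summing the squares of a real basis of sections of a very ample power of $L$ gives some $q\in\R H_j$ without real zeros. Scale it so that $|q|>1$ on $\R X$, and set
\[
K=\{|q|\le1\},\qquad u=\frac1j\log|q|,\qquad v=-\frac1{2k}\log|g|-\frac R2,
\]
where $R=C_0+2\max u+1$. By (F3) we can move $x$ inside its component of $\R X$ until $|g(x)|\ge e^{-C_0k}$. Then $v(x)<-\max u<0$. Moreover $dd^cu=-\omega$, $dd^c(u+v)=-\omega/2$ and $p+1\le n$. Proposition \ref{prop:morse} deforms the constant map into $\{u<0,\ v<0\}$, which is contained in the required set.
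\end{proof}

\section{A local Lefschetz theorem}

By (F4), a map from a $p$-dimensional complex to $X$ can be deformed into $Z$, but the deformation may travel anywhere in $X$. For random $Z$ we can confine it.

\begin{thm}\label{thm:lef}
Let $K\subset U\subset X\setminus\R X$ be invariant sets, with $K$ compact and $U$ open, and let $R,\eps>0$. There exists $c>0$ such that, with probability at least $1-e^{-cd^{n+1}}$, there are $1\le k\le\eps d$ and $g\in\R H_k$ with $\|g\|_\infty=1$ having the following property. For every $P$, every continuous equivariant map
\[
\phi:P\to K\cap\{|g|\ge e^{-Rk}\}
\]
is equivariantly homotopic, inside $U$ and relative to $\phi^{-1}(Z)$, to a map into $Z$.
\end{thm}

\begin{remark}
By (F3), the excluded set $\{|g|<e^{-Rk}\}$ fills at most a fraction $C_0/R$ of the volume of $X$. When $P$ has dimension zero, the theorem bounds the probability that $Z$ misses an open set. For complex gaussian hypersurfaces, such hole probabilities were estimated at the same speed $d^{n+1}$ by Shiffman, Zelditch and Zrebiec \cite{SZZ}.
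\end{remark}

\begin{proof}
Let $\chi:X\to[0,1]$ be smooth and invariant, equal to $0$ on $K$ and to $1$ outside a compact subset of $U$. Set $K'=\{\chi\le1/2\}\subset U$. Choose $\eta>0$, and then decrease $\eps$, so that
\[
10\eta\,dd^c\chi\le\frac\omega4,\qquad 5\eps\le\frac14,\qquad 5R\eps\le\eta .
\]
We work on the event of Proposition \ref{prop:g} for $K',\eta,\eps$, and take the section $g$ which it provides. Consider
\[
u=\frac1d\log|s|+3\eta,\qquad v=10\eta\chi-\frac5d\log|g|-5\eta .
\]

We check the hypotheses of Proposition \ref{prop:morse}. Off $Z$, the form $dd^cu+\omega$ is a multiple of the pullback of the Fubini--Study form by the map $[s_1:\cdots:s_r]$ to $\CP^{r-1}$. So $dd^cu=-\omega$ on the kernel of the differential of this map, which has complex dimension at least $n-r+1=p+1$. Off the zeros of $g$,
\[
dd^cv=10\eta\,dd^c\chi+\frac{5k}{d}\,\omega\le\frac\omega2 .
\]
Hence $dd^c(u+v)\le-\omega/2$ on the same kernel. On the image of $\phi$ we have $v\le5R\eps-5\eta\le-4\eta$, while $u<4\eta$ everywhere by \eqref{eq:mod}.

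Proposition \ref{prop:morse} now deforms $\phi$ inside $\{v<0\}$, relative to $\phi^{-1}(Z)$, to a map along which $|s|<e^{-3\eta d}$. Since $\chi\ge0$ and $|g|\le1$, the inequality $v<0$ implies both $\chi<1/2$ and $|g|>e^{-\eta d}$. Therefore $\{v<0\}\subset K'$, and by the choice of $g$ we have $\delta(s,\cdot)>e^{-\eta d}$ on $\{v<0\}$. The new map thus takes values in the set $N$ of Proposition \ref{prop:newton}, which pushes it into $Z$. This last homotopy stays within $2e^{-2\eta d}$ of $K'$, hence inside $U$.
\end{proof}

\section{Applications to the type of a random variety}

We now prove the two halves of Theorem A.

\subsection{Spheres dual to the real components}

\begin{thm}\label{thm:upper}
There exists $c>0$ such that the following holds with probability at least $1-e^{-cd^{n+1}}$. For every component $F$ of $\R Z$ there is a map $\gamma:S^p\to Z$, null-homotopic in $X$, whose mod $2$ intersection number is $1$ with $F$ and $0$ with every other component of $\R Z$. In particular $Z$ is not of type I.
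\end{thm}

\begin{proof}
We may assume that $\R X\ne\emptyset$ and that $s$ vanishes transversally. Take $K$ and $R$ from Proposition \ref{prop:sphere}, and work on the event of Theorem \ref{thm:lef} with $U=X\setminus\R X$ and $\eps=1$. Let $x\in F$. The two statements together show that the constant map $S^p\to\{x\}$ is equivariantly homotopic in $X$ to a map
\[
\phi_1:S^p\to Z\setminus\R Z .
\]
Choose holomorphic coordinates on $Z$, centered at $x$, in which conjugation is the standard one. For small $\lambda>0$ define
\[
\phi_0:S^p\to Z,\qquad \phi_0(y_0,\ldots,y_p)=i\lambda\,(y_1,\ldots,y_p).
\]
This map is also equivariantly homotopic to the constant one. On the hemisphere $D=\{y_0\ge0\}$ it meets $\R Z$ only at the pole, and it does so transversally. Let $\Phi:S^p\times[0,1]\to X$ be an equivariant homotopy from $\phi_0$ to $\phi_1$.

The cylinder $A=\partial D\times[0,1]$ is built from $\partial A$ by attaching cells of dimension at most $p$, which the involution exchanges in pairs. Using (F4), we push one cell of each pair into $Z$, in order of increasing dimension, and move the other cell symmetrically. Thus $\Phi|_A$ is equivariantly homotopic, relative to $\partial A$, to a map $\Psi:A\to Z$. Since $\Psi(\partial A)$ misses $\R Z$, we can also make $\Psi$ transverse to $\R Z$, equivariantly and relative to $\partial A$. The preimage under $\Psi$ of each component of $\R Z$ is then a finite set with a free involution, so it has even cardinality.

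Define $\gamma$ on the sphere $\partial(D\times[0,1])$ by $\phi_0$ on $D\times\{0\}$, by $\Psi$ on $A$, and by $\phi_1$ on $D\times\{1\}$. The first piece meets $F$ once and misses the other components. The second meets every component an even number of times, and the third misses $\R Z$. So $\gamma$ has the stated intersection numbers. In $X$ it is homotopic to the restriction of $\Phi$, which extends over $D\times[0,1]$.

Finally, every class of $H^p(X;\Z_2)$ vanishes on $\gamma$, and the class dual to $\R Z$ does not. Hence $Z$ is not of type I.
\end{proof}

\subsection{A ball of varieties of type I}

For the lower bound we construct a ball of radius $e^{-Cd}$ on which $Z$ has a map to $\CP^p$ with totally real fibers over $\RP^p$. Such maps are the classical certificate for dividing curves \cite{Rokhlin}; for higher dimensions see \cite{KS}. Write the points of $\CP^n$ as $[y:z]$, with $y=(y_0,\ldots,y_p)$ and $z=(z_1,\ldots,z_r)$, and set
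\[
W=\{[y:z]\in\RP^n:\ |y|=1,\ 1\le|z_i|\le3\text{ for all }i\}.
\]
The next statement reduces the construction to projective space. Its first step is a weak form of Scheiderer's theorem on totally real divisors \cite{Scheiderer}, and we include the argument.

\begin{prop}\label{prop:pi}
Assume $\R X\ne\emptyset$. There exist an even integer $b$, a finite real morphism $\pi:X\to\CP^n$ with $\pi^*\mathcal O(1)=L^b$, and an open set $V\subset\RP^n$ containing $W$, such that $\pi^{-1}(V)$ consists of $\deg\pi$ disjoint open subsets of $\R X$, each mapped homeomorphically onto $V$.
\end{prop}

\begin{proof}
Take $a$ even with $L^a$ very ample. By Bertini's theorem there are $\tau_1,\ldots,\tau_{n-1}\in\R H_a$ which cut out transversally a connected curve $\Gamma$ with $\R\Gamma\ne\emptyset$. Let $\beta$ be its genus, and choose $j$ such that $\mu=\deg(L^{aj}|_\Gamma)>\beta$.

Since $\R\Gamma$ is infinite, there is a nonempty open set $O\subset(\R\Gamma)^\mu$ of tuples of distinct points such that no nonzero holomorphic $1$-form vanishes at $\beta$ of them. The Abel--Jacobi map
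\[
O\to\mathrm{Pic}^0(\Gamma)(\R),\qquad (x_i)\mapsto\mathcal O(x_1+\cdots+x_\mu)\otimes L^{-aj},
\]
is then a submersion, and it remains one when any single $x_i$ is held fixed. The target is a compact abelian Lie group, so its torsion points are dense and the image contains one. The fiber over this point is a manifold on which each $x_i$ has nonzero differential. It therefore contains an arc along which all the $x_i$ move with nonzero speed.

Take $l$ distinct nearby points of this arc, where $l$ is a large multiple of the order of the torsion point, and set $b=ajl$. We obtain $l\mu$ distinct real points which form the divisor of a section of $L^b|_\Gamma$. After scaling, this section is real. By Serre's vanishing theorem it extends to $X$, and taking the real part gives an extension $f_n\in\R H_b$.

Choose $\tau_0\in\R H_a$ which vanishes at none of these points. For small $\lambda>0$ set
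\[
f_0=\tau_0^{b/a},\qquad f_i=\prod_{e=1}^{b/a}(\tau_i-e\lambda\tau_0)\quad(1\le i<n).
\]
The system $f_1=\cdots=f_n=0$ splits into small real perturbations of the system $\tau_1=\cdots=\tau_{n-1}=f_n=0$. Each of them has only real and transverse solutions, at which $\tau_0\ne0$. In particular no two of them share a solution. Thus $\pi=[f_0:\cdots:f_n]$ is a morphism, finite because $L$ is ample, and its fiber over $[1:0:\cdots:0]$ is reduced and real. A small real neighborhood $V$ of this point has the required covering property. Since $W$ is a compact subset of the affine chart $\{z_1\ne0\}$, we can compose $\pi$ with a real projective transformation so that $W\subset V$.
\end{proof}

\begin{thm}\label{thm:lower}
Assume $\R X\ne\emptyset$ and let $b$ be as above. For all large multiples $d$ of $2b$, the variety $Z$ is of absolute type I with probability at least $e^{-Cd^{n+1}}$. For Kostlan polynomials, $Z$ is of type I with probability at least $e^{-Cd^{n+1}}$ for all large $d$.
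\end{thm}

\begin{proof}
In the first case take $\pi$ from Proposition \ref{prop:pi} and write $d=bm$ with $m$ even. In the Kostlan case take $\pi$ to be the identity, $V=\RP^n$, $b=1$ and $m=d$. Let $l=\lfloor m/2\rfloor$ and consider the forms of degree $m$
\[
Q_i(y,z)=z_i^{m-2l}\prod_{j=1}^l\Big(z_i^2-(1+j/l)^2(y_0^2+\cdots+y_p^2)\Big),\qquad 1\le i\le r .
\]
For a real unit vector $y$, the form $Q_i$ is a monic polynomial in $z_i$ with $m$ real roots, at mutual distance at least $1/l$. Around each root take the closed interval of radius $1/(3l)$. At its two endpoints $Q_i$ has opposite signs. The $j$-th root on either side of an endpoint is at distance at least $j/(3l)$ from it, so at the endpoints
\[
|Q_i|\ge\min_{0\le j\le m}\frac{j!\,(m-j)!}{(3l)^m}\ge\frac{m!}{(3m)^m}\ge 9^{-m}.
\]
For each $y$, the products of these intervals give $m^r$ disjoint boxes in the real fiber of $[y:z]\mapsto[y]$. When $m$ is even the boxes lie in $W$. In both cases they lift to $m^r\deg\pi$ disjoint boxes in $\R X$.

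Let $s^0=\pi^*(Q_1,\ldots,Q_r)$, so that $\|s^0\|\le e^{Cd}$. We have $|s^0_i|\ge e^{-Cd}$ on the $i$-th pair of faces of every lifted box. We also have $|s^0|\ge e^{-Cd}$ on the complex set $\pi^{-1}\{y=0\}$, where $Q_i=z_i^m$. By (F1) there is $C_1$ such that every real system $s$ with $\|s-s^0\|\le e^{-C_1d}$ has two properties. It has no zero on $\pi^{-1}\{y=0\}$. And $s_i$ has opposite signs on the $i$-th pair of faces of every lifted box, so that each of these boxes contains a zero of $s$, by the Poincar\'e--Miranda theorem.

Suppose that such an $s$ vanishes transversally. Then $\rho=[y]\circ\pi$ is a real morphism $Z\to\CP^p$ with $\rho^*\mathcal O(1)=L^b|_Z$. It is therefore finite and flat, of degree
\[
b^pd^r\int_Xc_1(L)^n=m^r\deg\pi .
\]
We have found this many distinct real points in every fiber over $\RP^p$. So these fibers are reduced and real: $\R Z=\rho^{-1}(\RP^p)$, and $\rho$ is a local diffeomorphism along $\R Z$. It follows that the class dual to $\R Z$ lies in $\rho^*H^p(\CP^p;\Z_2)$. This group is zero for odd $p$, and for even $p$ it is generated by the restriction of $(b\,c_1(L))^{p/2}$. Hence $Z$ is of type I, and of absolute type I when $b$ is even.

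The type does not change when $s$ is rescaled. So the conclusion holds for almost every $s$ in a ball of radius $e^{-C_2d}$ around the unit vector $s^0/\|s^0\|$. In dimension $O(d^n)$ such a ball has gaussian measure at least $e^{-Cd^{n+1}}$.
\end{proof}

Theorems \ref{thm:upper} and \ref{thm:lower} together give Theorem A.

\end{document}
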